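\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\PP}{{\bf P}}
\newcommand{\Ei}{{\mathcal E}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\Lin}{\operatorname{Lin}}
\newcommand{\Tran}{\operatorname{Tran}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\id}{{\rm id}}

\title{Rationality of the Ueno--Campana varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E$ be the elliptic curve $y^2=x^3+1$. It is proved that the quotients of $E^4$ and $E^5$ by the diagonal action of $\mu_6$ are rational. These were the two undecided members of Ueno's family. Consequently, the quotient of $\C^n$ by a crystallographic group whose linear part consists of $m$ scalars is rational exactly when $m>n$. The proof uses the root lattice of the complex reflection group $K_{32}$.
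\end{abstract}

\setcounter{tocdepth}{2}
{\footnotesize\tableofcontents}

\section*{Introduction}

Popov \cite{Po} classified the irreducible crystallographic groups generated by complex reflections, and Rains \cite{Ra} showed that their quotients are weighted projective spaces. This paper concerns the opposite extreme: crystallographic groups whose linear parts are scalars. In dimension $n\geqslant2$ such a group contains no reflections. The quotients were studied by Ueno \cite{Ue} and Campana \cite{Ca}, and their rationality has been decided in all cases but two, a fourfold and a fivefold. For the fivefold even unirationality was, as far as I know, unproved. I show that both are rational.

The proof rests on the lattice ${\sf E}_8$. The group $\mu_6$ acting on $E^4$ is the center of the reflection group $K_{32}$, whose root lattice is unimodular; we check this with the operator $S$ of \cite{Po}, whose determinant is read off from cyclic products. The root lattice converts four points of $E$ into eight points of a plane. The resulting configurations depend on only three parameters. The lost parameter is the choice of a cubic through the eight points, so that a fifth point of $E$ becomes an arbitrary point of the plane.

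Several ingredients are due to others. That the lattice of $K_{32}$ is ${\sf E}_8$ is classical, and the relevance of ${\sf E}_8$ to the fourfold was discovered experimentally by Mellit \cite{Mel}. The construction of a del Pezzo surface from a homomorphism of a root lattice to an elliptic curve goes back to M\'erindol \cite{Mer}; see also Looijenga \cite{Lo}. Producing an automorphism of the surface from an eigenvector of a Weyl group element is the method of McMullen \cite{Mc}. What is new here is the use of these constructions to parametrize Ueno's varieties.

\section{Notation and formulation of the problem}

Throughout, $k$ is a field of characteristic different from $2$ and $3$ that contains a primitive cube root of unity.

\subsection{Notation}\label{not}

Let $\omega=e^{2\pi i/3}$, $\theta=\omega-\overline\omega=\omega(1-\omega)$, $\Ei=\Z[\omega]$, and $\mu_6=\Ei^\times$. The letter $\omega$ also denotes a fixed primitive cube root of unity in $k$. Let $E$ be the elliptic curve
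$$y^2=x^3+1$$
over $k$, with origin $o$ at infinity. The ring $\Ei$ acts on $E$ by $[\omega](x,y)=(\omega x,y)$. The group $\mu_6$ acts by the six maps $(x,y)\mapsto(\zeta^2x,\zeta^3y)$, where $\zeta\in k$ and $\zeta^6=1$. We put
$$X_n=E^n/\mu_6,$$
the action being diagonal.

If $N$ is a free $\Ei$-module of rank $n$, we write
$$A_N=\Hom_\Ei(N,E),\qquad L_N=k(A_N).$$
A basis of $N$ identifies $A_N$ with $E^n$ and the field $L_N^{\mu_6}$ with $k(X_n)$. The generic point of $A_N$ is an injective $\Ei$-linear map $N\to E(L_N)$, which we call \textit{the generic homomorphism}.

By the \textit{coordinates} of a point of $\PP^2$ we mean the ratios of its homogeneous coordinates.

\subsection{Main problem}

Let $W$ be a discrete cocompact group of motions of the Hermitian affine space $\C^n$. As in \cite{Po}, $\Lin W$ is its group of linear parts and $\Tran W$ is its group of translations. We call $W$ \textit{scalar of order $m$} if $\Lin W$ consists of $m$ scalar operators.

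The problem is \textit{to find all scalar groups $W$ for which $\C^n/W$ is a rational variety}.

\subsubsection{Proposition}\label{red}
{\it Let $W$ be scalar of order $m$. Then $m\in\{1,2,3,4,6\}$. If $m\geqslant3$, then $\C^n/W$ is isomorphic to
$$X_{n,m}=(\C/\Z[\zeta])^n/\langle\zeta\rangle,\qquad\text{where}\quad\zeta=e^{2\pi i/m}.$$}

\begin{proof}
By Bieberbach's theorem, $T=\Tran W$ has rank $2n$. The characteristic polynomial of $\zeta$ on $T$ is $(x^2-2(\re\zeta)x+1)^n$. Hence the algebraic integer $2\re\zeta$ is rational, which gives the list of orders.

Let $m\geqslant3$. An element with linear part $\zeta$ has a fixed point, so $W=T\rtimes\langle\zeta\rangle$. The ring $\Z[\zeta]$ is principal, so $T$ is a free module of rank $n$ over it. A basis of this module is a basis of $\C^n$.
\end{proof}

The $X_{n,m}$ are called \textit{the Ueno--Campana varieties}. For $k=\C$ we have $X_{n,6}=X_n$.

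\subsection{What is already known: the case $n\geqslant m$}\label{big}

In this case every singular point of $\C^n/W$ has type $\frac1d(1,\ldots,1)$ with $d\leqslant n$, and is therefore canonical. The form $(dz_1\wedge\cdots\wedge dz_n)^{\otimes m}$ descends to a regular form on a resolution. So the quotient is not rational, and not even uniruled; see \cite[\S16]{Ue} and \cite{KL}.

\subsection{What is already known: the case $n<m$}\label{small}

In this case the quotient is rationally connected \cite{Ca,KL}. Table~1 records the results on its rationality.

\begin{center}
\textbf{Table 1.} The quotients with $n<m$\\[2mm]
\begin{tabular}{|c|l|l|}
\hline
$(n,m)$&Known property&Source\\
\hline
$n\leqslant2$&rational&classical\\
$(3,6)$&rational&Oguiso and Truong \cite{OT}\\
$(3,4)$&unirational&Catanese, Oguiso and Truong \cite{COT}\\
$(3,4)$&rational&Colliot-Th\'el\`ene \cite{CT}\\
$(4,6)$&unirational&Catanese, Oguiso and Verra \cite{COV}\\
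$(5,6)$&rationally connected&Koll\'ar and Larsen \cite{KL}\\
\hline
\end{tabular}
\end{center}

The last two lines are the open cases; see \cite{COV}. The closest work is that of Mellit \cite{Mel}. He deduced the rationality of $X_{4,6}$ and $X_{5,6}$ from conjectures on the number of rational curves of certain types through a general point, and supported these conjectures by computer experiments. Our proof does not use them.

\subsection{Examples}\label{exs}

Let $(x_1,y_1)$ and $(x_2,y_2)$ be the coordinates on two copies of an elliptic curve, and let $\xi=x_2/x_1$, $\eta=y_2/y_1$.

a) Take $y^2=x^3+1$ and $m=3$. Then $\C(X_{2,3})=\C(\xi,y_1,y_2)$, and $y_2^2-1=\xi^3(y_1^2-1)$. This is a conic over $\C(\xi)$ with the point $(1,1)$, so $X_{2,3}$ is rational.

b) Take $y^2=x^3-x$ and $m=4$. Then $\C(X_{2,4})=\C(\xi,\eta,x_1^2)$, and $x_1^2=(\eta^2-\xi)/(\eta^2-\xi^3)$. So $X_{2,4}$ is rational.

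\section{Formulation of the results}

\subsection{Rationality: the result}

\subsubsection{Theorem {\rm(The two remaining varieties)}}\label{main}
{\it The varieties $X_4=E^4/\mu_6$ and $X_5=E^5/\mu_6$ are rational over $k$.}

\subsubsection{Theorem {\rm(Scalar groups with rational quotient)}}\label{class}
{\it Let $W$ be a scalar group of order $m$ acting on $\C^n$. Then $\C^n/W$ is rational if and only if $m>n$.}

\medskip
\noindent Both theorems are proved in Section \ref{end}.

\subsection{Ingredients of the parametrization}

Fix a \textit{frame}, that is, four points $q_1,\ldots,q_4\in\PP^2(k)$ no three of which are collinear. A point of $(\PP^2)^4$ is regarded as a configuration of eight points of the plane, the first four being the frame. In Section \ref{eight} we construct a subvariety $B\subseteq(\PP^2)^4$ from the root lattice of $K_{32}$.

\subsubsection{Theorem {\rm(Structure of $X_3$, $X_4$, $X_5$)}}\label{str}
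{\it The variety $B$ has dimension $3$, and there are birational maps over $k$
$$X_3\dashrightarrow B,\qquad X_4\dashrightarrow B\times\PP^1,\qquad X_5\dashrightarrow B\times\PP^2.$$
The factor $\PP^1$ is the pencil of cubics through the eight points. The factor $\PP^2$ is the plane in which they lie.}

\medskip
\noindent The proof occupies Sections \ref{lat} and \ref{proofs}.

\subsection{Fields of definition}

The curve $E$, the group scheme $\mu_6$, and the quotient $X_n$ are defined over the prime field. Without cube roots of unity we obtain a weaker conclusion.

\subsubsection{Theorem {\rm(Arbitrary ground field)}}\label{uni}
{\it The varieties $X_4$ and $X_5$ are unirational over every field of characteristic different from $2$ and $3$, in particular over $\Q$.}

\medskip
\noindent The proof is in Section \ref{desc}.

\subsection{Automorphisms}

Let $k=\C$. An automorphism $f$ of a smooth projective variety $X$ is \textit{primitive} if there is no dominant rational map $\pi\colon X\dashrightarrow X'$ with $0<\dim X'<\dim X$ and $\pi f=f'\pi$ for some birational self-map $f'$ of $X'$. Oguiso \cite{O1} posed the problem of finding rational manifolds with primitive automorphisms of positive entropy. Examples exist in dimension $3$ \cite{OT} and in all even dimensions \cite{O2}. I know of no earlier example in dimension $5$.

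\subsubsection{Theorem {\rm(A rational fivefold)}}\label{dyn}
{\it There is a smooth projective rational fivefold on which $\GL_5(\Ei)/\mu_6$ acts faithfully by biregular automorphisms. Some of these automorphisms are primitive and have positive entropy.}

\medskip
\noindent The proof is in Section \ref{aut}. Rationality is its only new ingredient.

\subsection{Further remarks}

a) The construction shows why the series stops at $n=5$. A sixth point of $E$ would give a second point of the plane, but this point must lie on the same cubic as the first.

b) By the criterion of \cite{KL}, there are other uniruled quotients of abelian varieties by cyclic groups. One is the quotient of the Jacobian of $y^3=x^5+1$ by the evident group of order $15$. Our method does not apply to it.

\medskip
\noindent\textbf{Question.} Is this fourfold rational? Are $X_4$ and $X_5$ rational over $\Q$?

\section{Several auxiliary results}

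\subsection{Recognizing the field of invariants}

\subsubsection{Lemma}\label{rec}
{\it Let $N$ be a free $\Ei$-module with basis $\nu_1,\ldots,\nu_n$, let $L=L_N$, and let $b\colon N\to E(L)$ be the generic homomorphism. Let $M$ be a field with $k\subseteq M\subseteq L^{\mu_6}$. Suppose that there are an elliptic curve $C$ over $M$ and an isomorphism of elliptic curves $E_L\to C_L$ that sends every $b(\nu_j)$ to a point of $C(M)$. Then $M=L^{\mu_6}$.}

\begin{proof}
As $j(C)=0$, the curve $C$ has an equation $y^2=x^3+t$ with $t\in M$. The isomorphism then has the form $(x,y)\mapsto(u^2x,u^3y)$, where $u\in L$ and $u^6=t$. So the coordinates of the points $b(\nu_j)$ lie in $M(u)$. They generate $L$, whence $[L:M]\leqslant6=[L:L^{\mu_6}]$.
\end{proof}

\subsection{The threefold $X_3$}

Over $\C$, the rationality of $X_3$ is due to Oguiso and Truong \cite{OT}. We need generators defined over the prime field, so we include a proof.

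\subsubsection{Proposition}\label{three}
{\it Let $(x_j,y_j)$, $j=1,2,3$, be the coordinates on $E^3$, and let $l_j=(y_j-y_1)/(x_j-x_1)$ for $j=2,3$. Then
$$k(X_3)=k(l_3/l_2,\;x_2/x_1,\;x_3/x_1).$$
In particular, $X_3$ is rational. So is $X_2$.}

\begin{proof}
The functions $u_j=x_j/l_2^2$, $w_j=y_j/l_2^3$, and $l=l_3/l_2$ are invariant. By Lemma \ref{rec}, the $u_j$ and $w_j$ generate $k(X_3)$. We have
$$w_2=w_1+(u_2-u_1),\qquad w_3=w_1+l(u_3-u_1).$$
Dividing $w_j^2-w_1^2=u_j^3-u_1^3$ by $u_j-u_1$, we obtain
\begin{align*}
2w_1+(u_2-u_1)&=u_1^2+u_1u_2+u_2^2,\\
2lw_1+l^2(u_3-u_1)&=u_1^2+u_1u_3+u_3^2.
\end{align*}
The first equation gives $k(X_2)=k(u_1,u_2)$ and $k(X_3)=k(l,u_1,u_2,u_3)$. Put $\xi_j=u_j/u_1=x_j/x_1$. Eliminating $w_1$, we find
$$u_1\bigl(l(1+\xi_2+\xi_2^2)-(1+\xi_3+\xi_3^2)\bigr)=l(\xi_2-1)-l^2(\xi_3-1).$$
The right-hand side equals $l(w_2-w_3)/u_1$, which is nonzero. Hence the coefficient of $u_1$ is nonzero, and $u_1\in k(l,\xi_2,\xi_3)$.
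\end{proof}

\subsection{Del Pezzo surfaces of degree $1$}\label{dp}

Let $\Omega$ be an algebraically closed field containing $k$. Let $Y$ be a smooth projective surface over $\Omega$ with $-K_Y$ ample and $K_Y^2=1$. We use the following standard facts; see \cite{De} and \cite[Chap.\,III, \S3]{Ko}.

\begin{itemize}
\item[a)] The system $|-K_Y|$ is a pencil whose base scheme is one reduced point.
\item[b)] The anticanonical ring is generated by elements $s,t,x,y$ of degrees $1,1,2,3$ with one relation
$$y^2=x^3+f_4(s,t)\,x+f_6(s,t),$$
where $f_d$ is a form of degree $d$. The base point is $s=t=0$.
\item[c)] Every class $D$ with $D^2=D\cdot K_Y=-1$ is the class of a unique $(-1)$-curve.
\end{itemize}

Over $\C$, the normal forms in the next proof are part of the classification in \cite{DI}.

\subsubsection{Proposition {\rm(Three parameters)}}\label{par}
{\it Let $\sigma$ be an automorphism of $Y$ of order $3$. Suppose that $\sigma$ preserves a smooth anticanonical curve, and that this curve can be identified with $E_\Omega$ so that the base point is $o$ and $\sigma$ acts as $[\omega]$. Then $Y$ is isomorphic to a surface defined over $k(\alpha,\beta,\gamma)$ for some $\alpha,\beta,\gamma\in\Omega$.}

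\begin{proof}
The automorphism acts on the anticanonical ring. It is linear in $s,t$, and it sends $x$ to $cx+g_2$ and $y$ to $c'y+g_1x+g_3$, where $g_d$ is a form of degree $d$ in $s,t$. The relation in b) has no term linear in $y$, so $g_1=g_3=0$. It has no term in $x^2$, so $g_2=0$.

Choose eigenvectors $s,t$ such that the invariant curve is $t=0$. Multiplying the action in each degree $d$ by the $d$th power of a suitable scalar, we make $s$ invariant. The functions $x/s^2$ and $y/s^3$ are short Weierstrass coordinates on the invariant curve. Therefore $f_4(1,0)=0$, $f_6(1,0)\ne0$, and
$$\sigma(s,t,x,y)=(s,\delta t,\omega x,y),\qquad\text{where}\quad\delta^3=1.$$
Invariance of the relation means that
$$\omega f_4(s,\delta t)=f_4(s,t),\qquad f_6(s,\delta t)=f_6(s,t).$$

1) Let $\delta=1$. Then $f_4=0$, and $f_6$ has simple roots because $Y$ is smooth. A linear change of $s,t$ gives
$$f_6=st(s-t)(s-\alpha t)(s-\beta t)(s-\gamma t).$$

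2) Let $\delta=\omega$. After rescaling $s$, we have
$$f_4=\alpha s^2t^2,\qquad f_6=s^6+\beta s^3t^3+\gamma t^6.$$

3) Let $\delta=\omega^2$. After rescaling $s$, we have
$$f_4=\alpha's^3t+\alpha t^4,\qquad f_6=s^6+\beta s^3t^3+\gamma t^6.$$
Rescaling $t$, we achieve $\alpha'=0$ or $\alpha'=1$.
\end{proof}

\section{The root lattice and configurations of eight points}\label{lat}

\subsection{The operator $S$}\label{opS}

Let $V=\C^4$, with basis $e_1,\ldots,e_4$. Define a Hermitian form on $V$, linear in the first argument, by
$$\langle e_j\mid e_j\rangle=1,\qquad\langle e_j\mid e_{j+1}\rangle=\theta^{-1},\qquad\langle e_i\mid e_j\rangle=0\quad\text{if }|i-j|>1.$$
Its leading principal minors are $1,\frac23,\frac13,\frac19$, so it is positive definite. Consider the reflections of order $3$
$$R_ju=u-(1-\omega)\langle u\mid e_j\rangle e_j.$$
Their nonzero simple cyclic products, in the sense of \cite[\S1.6]{Po}, are
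$$c_j=1-\omega,\qquad c_{j,j+1}=(1-\omega)^2/3=-\omega.$$
They generate the Shephard--Todd group $K_{32}$, and
$$\Lambda=\Ei e_1\oplus\Ei e_2\oplus\Ei e_3\oplus\Ei e_4$$
is its root lattice; see \cite[Table 2]{Po}. We equip $V$ with the real form $(u,u')=2\re\langle u\mid u'\rangle$.

\subsubsection{Proposition}\label{unim}
{\it The lattice $\Lambda$ is even and unimodular. Hence it is isometric to ${\sf E}_8$.}

\begin{proof}
The dual of $\Ei$ with respect to the trace form is $\theta^{-1}\Ei$. The Hermitian form takes values in $\theta^{-1}\Ei$ on $\Lambda$, and $\theta^{-1}\Ei\cap\R=\Z$. So $\Lambda$ is integral and even.

A vector $u$ lies in the dual lattice if and only if $\langle u\mid e_j\rangle\in\theta^{-1}\Ei$ for all $j$. This condition says that $(\id-R_j)u\in\Ei e_j$ for all $j$. Thus the dual lattice is the lattice $\Lambda^*=S^{-1}\Lambda$ of \cite[\S4.2]{Po}, where
$$S=(\id-R_1)+\cdots+(\id-R_4).$$
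The matrix of $S$ is tridiagonal, with entries in $\Ei$. Its leading principal minors satisfy $d_j=c_jd_{j-1}-c_{j-1,j}d_{j-2}$ with $d_0=1$. This gives
$$d_1=1-\omega,\qquad d_2=-2\omega,\qquad d_3=-\omega(1-\omega),\qquad d_4=\omega^2.$$
So $\det S$ is a unit and $\Lambda^*=\Lambda$. Finally, ${\sf E}_8$ is the only positive definite even unimodular lattice of rank $8$.
\end{proof}

\subsection{Eight points of the plane}\label{eight}

Let $I$ be the lattice with orthogonal basis $h,\varepsilon_1,\ldots,\varepsilon_8$, where $h^2=1$ and $\varepsilon_i^2=-1$. Put
$$\kappa=3h-\varepsilon_1-\cdots-\varepsilon_8.$$
Then $\kappa^2=1$, so $I=\Z\kappa\oplus\kappa^\perp$. The lattice $\kappa^\perp$ is even, unimodular, and negative definite of rank $8$. Using Proposition \ref{unim}, \textit{we fix an identification $\Lambda=\kappa^\perp$ such that $u\cdot u'=-(u,u')$}. Any such identification will do.

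A \textit{root} is a vector $r\in\Lambda$ with $r\cdot r=-2$. For distinct $i,j,l$, the vectors
\begin{equation}\label{roots}
\varepsilon_i-\varepsilon_j,\qquad\varepsilon_i-\kappa,\qquad h-\varepsilon_i-\varepsilon_j-\varepsilon_l,\qquad h-\varepsilon_i-\varepsilon_j-\kappa
\end{equation}
are roots. Put
$$A=A_\Lambda\cong E^4,\qquad A^\circ=\{a\in A\mid a(r)\ne o\text{ for every root }r\}.$$
The set $A^\circ$ is open, dense, and $\mu_6$-invariant.

Let $L\supseteq k$ be a field and let $a\in A^\circ(L)$. Define a homomorphism $\rho_a\colon I\to\Pic E_L$ by
$$\rho_a(\kappa)=\OO(o),\qquad\rho_a(\lambda)=\OO(a(\lambda)-o)\quad\text{for }\lambda\in\Lambda.$$
The degree of $\rho_a(D)$ is $D\cdot\kappa$. In particular, $\rho_a(h)$ has degree $3$, and
$$\rho_a(\varepsilon_i)=\OO(p_i),\qquad\text{where}\quad p_i=a(\varepsilon_i-\kappa).$$
The complete linear system $|\rho_a(h)|$ embeds $E_L$ in a plane as a cubic. Since $\rho_a$ is nontrivial on the vectors \eqref{roots}, \textit{the nine points $p_1,\ldots,p_8,o$ are distinct and no three of them are collinear}. Therefore there is exactly one embedding
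$$\iota_a\colon E_L\to\PP^2_L$$
given by $|\rho_a(h)|$ such that $\iota_a(p_i)=q_i$ for $i=1,\ldots,4$. Let $C_a$ be its image, and put
$$\varphi(a)=\bigl(\iota_a(p_5),\ldots,\iota_a(p_8)\bigr).$$

This construction works in families. The bundles $\rho_a(h)=\OO(2o+a(h-3\kappa))$ form a line bundle on $A^\circ\times E$, whose direct image on $A^\circ$ is locally free of rank $3$. The sections $p_1,\ldots,p_4$ trivialize the associated plane bundle. So $\varphi\colon A^\circ\to(\PP^2)^4$ is a morphism over $k$. \textit{We define $B$ to be the closure of its image}.

For $\zeta\in\mu_6$ we have $\rho_{\zeta a}=[\zeta]_*\rho_a$. The uniqueness of $\iota_a$ then gives
\begin{equation}\label{inv}
\iota_{\zeta a}\circ[\zeta]=\iota_a,\qquad C_{\zeta a}=C_a,\qquad\varphi(\zeta a)=\varphi(a).
\end{equation}

\subsection{The surface $Y_a$ and its automorphism}

Let $\pi\colon Y_a\to\PP^2_L$ be the blow-up of the eight points $\iota_a(p_i)$. Its Picard lattice is $I$, with $-K_{Y_a}=\kappa$. We identify the strict transform of $C_a$ with $E_L$ by means of $\iota_a$. This curve is anticanonical, and restriction of line bundles to it is the map $\rho_a$.

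\subsubsection{Theorem}\label{tor}
{\it Let $L$ be algebraically closed and let $a\in A^\circ(L)$. Then
\begin{itemize}
\item[\rm a)] $Y_a$ is a del Pezzo surface of degree $1$, and the base point of $|-K_{Y_a}|$ is $o$;
\item[\rm b)] $Y_a$ has an automorphism $\sigma$ of order $3$ that preserves $E$ and acts on it as $[\omega]$.
\end{itemize}}

\begin{proof}
a) The curve $E$ is irreducible and has self-intersection $1$. By Nakai's criterion, it suffices to exclude an irreducible curve $Z$ disjoint from $E$. The class $r$ of such a curve lies in the negative definite lattice $\kappa^\perp$, so the adjunction formula gives $r\cdot r=-2$. But $\rho_a(r)$ is trivial, contrary to $a\in A^\circ$. The base point is $o$ because $\rho_a(\kappa)=\OO(o)$.

b) Let $w$ be the isometry of $I$ that fixes $\kappa$ and acts on $\Lambda$ as multiplication by $\omega$. As $a$ is $\Ei$-linear,
\begin{equation}\label{eig}
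\rho_a\circ w=[\omega]_*\circ\rho_a.
\end{equation}
By c) of Section \ref{dp}, the classes $w\varepsilon_1,\ldots,w\varepsilon_8$ are represented by $(-1)$-curves. These curves are disjoint, since the classes are orthogonal. Contracting them gives a smooth rational surface of Picard rank $1$. We thus obtain a morphism $\pi'\colon Y_a\to\PP^2$ under which a line pulls back to $wh$.

Each contracted curve meets $E$ transversally in one point, so $\pi'$ embeds $E$ as a plane cubic. By \eqref{eig}, this embedding is given by $|[\omega]_*\rho_a(h)|$, and $\pi'$ is the blow-up of the points $\pi'([\omega]p_i)$. So both $\pi'\circ[\omega]$ and $\pi|_E$ are given by $|\rho_a(h)|$. After composing $\pi'$ with a projective transformation, we may assume that
$$\pi'\circ[\omega]=\pi|_E.$$
Now $\pi$ and $\pi'$ are blow-ups of the same eight points. Hence $\sigma=\pi'^{-1}\circ\pi$ is an automorphism of $Y_a$. It acts on $E$ as $[\omega]$ and on $I$ as $w$.

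The automorphism $\sigma^3$ is trivial on $I$, so it descends to a projective transformation that fixes the frame. Therefore $\sigma^3=\id$.
\end{proof}

\subsubsection{Corollary}\label{dim}
{\it $\dim B\leqslant3$.}

\begin{proof}
Let $a$ be the generic point of $A$, and let $\Omega$ be an algebraic closure of $k(A)$. The field $k(B)\subseteq\Omega$ is generated by the coordinates of the points $\iota_a(p_i)$.

By Theorem \ref{tor} and Proposition \ref{par}, $(Y_a)_\Omega$ is obtained by base change from a del Pezzo surface $Y_0$ over an algebraically closed subfield $\Omega_0\subseteq\Omega$ of transcendence degree at most $3$ over $k$. This base change does not alter the Picard lattice. So the eight exceptional curves of $\pi$ come from $Y_0$.

Contract them over $\Omega_0$, and move the images of the first four to the frame. The resulting morphism $Y_0\to\PP^2_{\Omega_0}$ becomes $\pi$ over $\Omega$, because a projective transformation fixing the frame is trivial. Hence all the points $\iota_a(p_i)$ lie in $\PP^2(\Omega_0)$, and $k(B)\subseteq\Omega_0$.
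\end{proof}

\section{The structure of $X_3$, $X_4$, and $X_5$}\label{proofs}

\subsection{Recovering $a$ from the plane}

\subsubsection{Lemma}\label{back}
{\it Let $a\in A^\circ(L)$. Let $M\subseteq L$ be a subfield that contains $k$ and the coordinates of the eight points $\iota_a(p_i)$. Then
\begin{itemize}
\item[\rm a)] the cubics through these points form a pencil defined over $M$;
\item[\rm b)] the only other base point of the pencil is $\iota_a(o)$; it is $M$-rational, and any two members are smooth and transverse there;
\item[\rm c)] if $C_a$ is defined over $M$, then $\iota_a(a(\lambda))$ is $M$-rational for every $\lambda\in\Lambda$.
\end{itemize}}

\begin{proof}
The blow-up $Y_a$ is defined over $M$, and the cubics in question correspond to its anticanonical curves. The point $o$ lies on no exceptional curve of $\pi$, since $o\ne p_i$. So a) and b) follow from Theorem \ref{tor}\,a) and from a) of Section \ref{dp}.

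For c), write $\kappa+\lambda=dh-\sum m_i\varepsilon_i$. The line bundle $\OO_{C_a}(d)\bigl(-\sum m_i\iota_a(p_i)\bigr)$ is defined over $M$ and has degree $1$. Its unique effective divisor is therefore an $M$-rational point. This point is $\iota_a(a(\lambda))$, because $\rho_a(\kappa+\lambda)=\OO(a(\lambda))$.
\end{proof}

\subsection{The cases $n=4$ and $n=5$}\label{four}

Let $a$ be the generic point of $A$. Let $F=k(B)$ be the subfield of $k(A)$ generated by the coordinates of the points $\iota_a(p_i)$. By \eqref{inv}, it consists of $\mu_6$-invariants. Let $G_0,G_1$ be cubic forms over $F$ that span the pencil of Lemma \ref{back}.

\medskip
1) \textbf{The case $n=4$.} Interchanging $G_0$ and $G_1$ if necessary, write the equation of $C_a$ as $G_0+zG_1=0$ with $z\in k(A)$. By \eqref{inv}, $z$ is invariant. By Lemma \ref{back}, $C_a$ with the origin $\iota_a(o)$ is an elliptic curve over $F(z)$, and all the points $\iota_a(a(\lambda))$ are rational over $F(z)$. Lemma \ref{rec} gives
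\begin{equation}\label{f4}
k(X_4)=F(z).
\end{equation}
This field has transcendence degree $4$ over $k$. In view of Corollary \ref{dim}, it follows that $\dim B=3$ and that $z$ is transcendental over $F$.

\medskip
2) \textbf{The case $n=5$.} Take $N=\Lambda\oplus\Ei$, so that $A_N=A\times E$. Let $(a,p)$ be its generic point, and write
$$\iota_a(p)=(z_1:z_2:1).$$
By \eqref{inv}, $z_1$ and $z_2$ are invariant. The point $p$ differs from $p_1,\ldots,p_8,o$. So $C_a$ is the only member of the pencil through $\iota_a(p)$, and it is defined over $F(z_1,z_2)$. Lemmas \ref{back} and \ref{rec} give
\begin{equation}\label{f5}
k(X_5)=F(z_1,z_2).
\end{equation}
As $F$ has transcendence degree $3$, the elements $z_1,z_2$ are algebraically independent over $F$.

\subsubsection{Remark}
By 1), $C_a$ is the generic member of the pencil. So the pencil has constant invariant $j=0$, and $Y_a$ has an equation $y^2=x^3+f_6(s,t)$. Thus $X_5$ is birational to a three-parameter family of such surfaces, each with a chosen contraction to the plane.

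\subsection{The case $n=3$}\label{sec3}

It remains to identify $B$. Consider the vector
$$v=2h-\varepsilon_1-\varepsilon_2-\varepsilon_3-\varepsilon_4-2\kappa.$$
We have $v\cdot\kappa=0$ and $(v,v)=4$. Suppose that $v=\alpha v'$ with $\alpha\in\Ei$ and $v'\in\Lambda$. As $\Lambda$ is even, $|\alpha|^2\leqslant2$. As $2$ is not a norm from $\Ei$, $\alpha$ is a unit. Hence
$$N=\Lambda/\Ei v$$
is a free $\Ei$-module of rank $3$. Let $a'$ be the generic point of the subvariety $A_N\subseteq A$. Its kernel is $\Ei v$, where all norms are divisible by $4$. So the kernel contains no roots, and $a'\in A^\circ(L_N)$.

Let $F'\subseteq L_N^{\mu_6}$ be the field generated by the coordinates of $\varphi(a')$. \textit{We claim that $C_{a'}$ is defined over $F'$.}

Identify points of $E$ with their images under $\iota_{a'}$. The bundle $\rho_{a'}(v)$ is trivial, which means that
$$\OO_{C_{a'}}(2)\cong\OO(p_1+p_2+p_3+p_4+2o).$$
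Conics cut out a complete linear system on a plane cubic. So some conic $Z$ cuts out this divisor. It passes through $p_1,\ldots,p_4,o$. No three of these points are collinear, so $Z$ is smooth and is the only conic through them. The five points are $F'$-rational by Lemma \ref{back}\,b), so $Z$ is defined over $F'$.

The cubic $C_{a'}$ is tangent to $Z$ at $o$. This is a linear condition over $F'$ on the members of the pencil, and by Lemma \ref{back}\,b) only one member satisfies it. The claim follows.

Lemmas \ref{back} and \ref{rec} now give $F'=L_N^{\mu_6}\cong k(X_3)$. So $\varphi(a')$ is a point of $B$ whose residue field has transcendence degree $3$. Since $B$ is irreducible of dimension $3$, this is its generic point. We obtain an isomorphism
\begin{equation}\label{f3}
F\cong F'\cong k(X_3),
\end{equation}
under which the coordinates of $\varphi(a)$ correspond to those of $\varphi(a')$. Together with Section \ref{four}, this proves Theorem \ref{str}.\qed

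\subsection{Rationality; proof}\label{end}

By \eqref{f3} and Proposition \ref{three}, $F$ is a purely transcendental extension of $k$. By \eqref{f4} and \eqref{f5}, so are $k(X_4)$ and $k(X_5)$. This proves Theorem \ref{main}.

We turn to Theorem \ref{class}. The condition $m>n$ is necessary by Section \ref{big}. Suppose that it holds. If $n=1$, the quotient is $\PP^1$. If $n\geqslant2$, it is $X_{n,m}$ by Proposition \ref{red}. The surfaces are covered by Section \ref{exs} and Proposition \ref{three}. The threefold $X_{3,6}$ is covered by Proposition \ref{three}, and $X_{3,4}$ is rational by \cite{CT}. The varieties $X_{4,6}$ and $X_{5,6}$ are rational by Theorem \ref{main}.\qed

\subsection{Automorphisms; proof}\label{aut}

We prove Theorem \ref{dyn} by the method of \cite{OT}. Let $k=\C$. The points of $E^5$ with nontrivial stabilizer in $\mu_6$ form a finite set, invariant under $\GL_5(\Ei)$. Blow up this set, and let $\widetilde X$ be the quotient of the result by $\mu_6$. Each stabilizer now fixes a divisor pointwise, so $\widetilde X$ is smooth. It is projective, and it is rational by Theorem \ref{main}. The group $\GL_5(\Ei)$ acts on it with kernel $\mu_6$.

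We use the dynamical degrees $d_p$ and the following result of Dinh and Nguy\^en \cite{DN}. If $\pi$ is a dominant rational map of projective varieties and $\pi f=f'\pi$, then
$$d_p(f)=\max_j\;d_j(f')\,d_{p-j}(f\mid\pi).$$
Here $j$ and $p-j$ range from $0$ to the dimensions of the base and the fiber, respectively. All the factors are at least $1$, and those of index $0$ equal $1$. In particular, a generically finite $\pi$ preserves the dynamical degrees.

The polynomial $x^5-x^4-x^3-x^2-x-1$ has one root $\alpha>1$, and its other roots lie in the open unit disc \cite{Br}. Its companion matrix belongs to $\GL_5(\Z)$ and defines an automorphism $f$ of $\widetilde X$. Computing on $E^5$, we get
$$d_1(f)=\alpha^2>1,\qquad d_2(f)=\alpha^2|\beta|^2<d_1(f),$$
where $\beta$ is a root of second largest modulus. By the Gromov--Yomdin theorem, the entropy of $f$ is $\max_p\log d_p(f)$, which is positive.

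If $f$ were not primitive, we would have
$$d_2(f)\geqslant d_1(f')\,d_1(f\mid\pi)\geqslant\max\{d_1(f'),\,d_1(f\mid\pi)\}=d_1(f),$$
a contradiction.\qed

\section{The case of a field without cube roots of unity}\label{desc}

In this section we prove Theorem \ref{uni}. By Theorem \ref{main}, we may assume that the ground field $k_0$ does not contain $\omega$. Put $k=k_0(\omega)$. Since $X_5$ dominates $X_4$, it suffices to treat $X_5$.

\subsection{Twisted forms}

Let $N$ be a free $\Ei$-module of rank $n$ with an antilinear involution $c$, and let $b$ be the generic homomorphism. The conjugation of $k/k_0$ extends uniquely to an involution $\tau$ of $L_N$ such that
$$\tau(b(\nu))=b(c\nu)\qquad\text{for all }\nu\in N.$$
This involution normalizes $\mu_6$. Put
$$F(N)=(L_N^{\mu_6})^\tau.$$
If $N$ has a basis fixed by $c$, then $F(N)=k_0(X_n)$.

\subsubsection{Lemma}\label{isog}
{\it Each of the fields $F(N)$ and $k_0(X_n)$ embeds in the other over $k_0$.}

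\begin{proof}
The vectors $\nu+c\nu$ and $\theta(\nu-c\nu)$ are fixed by $c$, and they span $N\otimes\Q$ over $\Q(\omega)$. So there is a submodule $N'\subseteq N$ of rank $n$ with a fixed basis. Choose an integer $d>0$ with $dN\subseteq N'$. The inclusions $dN\subseteq N'\subseteq N$ induce isogenies compatible with $\mu_6$ and $\tau$. Therefore
$$F(N)\cong F(dN)\subseteq F(N')\subseteq F(N),$$
and $F(N')=k_0(X_n)$.
\end{proof}

\subsection{An involution of the root lattice}

Define an antilinear involution $c$ of $\Lambda$ by $ce_j=(-1)^je_j$. Since $\theta$ is purely imaginary, $c$ preserves the form $(\cdot\,,\cdot)$. We extend it to $I$ by $c\kappa=\kappa$.

\subsubsection{Lemma}\label{perm}
{\it The identification $\Lambda=\kappa^\perp$ can be chosen so that $c$ fixes $h$ and acts on the $\varepsilon_i$ by the permutation $(12)(34)(56)(78)$.}

\begin{proof}
An isometric involution is determined by its $(-1)$-eigenlattice, which is a primitive sublattice. For the permutation, this lattice is spanned by the four orthogonal roots $\varepsilon_1-\varepsilon_2,\ldots,\varepsilon_7-\varepsilon_8$. For $c$, it has the $\Z$-basis $e_1,\theta e_2,e_3,\theta e_4$. Another basis is
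$$e_1,\qquad e_3,\qquad r=\theta e_2+e_1-e_3,\qquad\theta e_4+e_3-r,$$
and this one consists of orthogonal roots. So it suffices to show that quadruples of orthogonal roots spanning primitive sublattices form a single orbit of the Weyl group.

The roots orthogonal to one, two, and three mutually orthogonal roots of ${\sf E}_8$ form systems of types ${\sf E}_7$, ${\sf D}_6$, and ${\sf A}_1+{\sf D}_4$. The Weyl group of an irreducible simply laced system is transitive on its roots. Hence ordered orthogonal quadruples form at most two orbits. One orbit contains a quadruple lying in a subsystem ${\sf D}_4$, and the span of that quadruple is not primitive.
\end{proof}

\subsection{Unirationality; proof}

Use the identification of Lemma \ref{perm}, and write $i\mapsto\bar\imath$ for the permutation. Take the frame
$$q_1=(\omega:1:0),\quad q_2=(\omega^2:1:0),\quad q_3=(\omega:0:1),\quad q_4=(\omega^2:0:1),$$
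so that $\tau q_i=q_{\bar\imath}$.

Give $\Lambda\oplus\Ei$ the involution that is $c$ on $\Lambda$ and conjugation on $\Ei$. In the notation of Section \ref{four}, we have $\tau p=p$, $\tau p_i=p_{\bar\imath}$, and $\tau\rho_a(h)=\rho_a(h)$. By its uniqueness, $\iota_a$ commutes with $\tau$. So $\tau$ fixes $z_1$ and $z_2$, and it sends the coordinates of $\iota_a(p_i)$ to those of $\iota_a(p_{\bar\imath})$. In particular, $\tau$ preserves $F$, and \eqref{f5} gives
$$F(\Lambda\oplus\Ei)=F^\tau(z_1,z_2).$$

The vector $v$ of Section \ref{sec3} is fixed by $c$, so $c$ acts on $\Lambda/\Ei v$. The preceding argument applies to $a'$ as well, and shows that the isomorphism $F\cong F'$ in \eqref{f3} commutes with $\tau$. Hence
$$F^\tau\cong F(\Lambda/\Ei v).$$
Applying Lemma \ref{isog} twice, we obtain embeddings
$$k_0(X_5)\hookrightarrow F^\tau(z_1,z_2)\hookrightarrow k_0(X_3)(z_1,z_2).$$
The three generators in Proposition \ref{three} are defined over $k_0$, so the last field is purely transcendental over $k_0$. This proves Theorem \ref{uni}.\qed

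\end{document}
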